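\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}\newcommand{\cA}{\mathcal A}\newcommand{\bv}{\mathbf v}
\newcommand{\p}{\partial}\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{The sharp stability threshold of the linearly stratified density\\ in a porous medium with inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}
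\maketitle

\begin{abstract}
We determine how large a disturbance of the stratified density $N^2x_2$ on $\R^2$ may be when inertia is kept in Darcy's law, that is, in the Boussinesq equations with velocity damping $\kappa>0$. For every integer $m\ge4$ and large $N/\kappa$, the threshold in $H^m$ is
\[
g(N,\kappa)=\kappa^{3/4}N^{1/4}\log(N/\kappa),
\]
up to constants depending only on $m$. Every disturbance of size at most $cg$ generates a global solution that returns to the stratified state. Some smooth, compactly supported disturbance of size at most $Cg$ blows up in finite time. Thus both the power and the logarithm are sharp.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Stability thresholds}
An asymptotic stability theorem becomes quantitative when it tells how the admissible size of the disturbance depends on the physical parameters. Jo and Kim \cite{JK} posed this problem for flows through a porous medium, with the strength of the stratification as the parameter. A full answer consists of a function $g$, a proof that all disturbances smaller than $cg$ die out, and a disturbance of size $Cg$ that does not.

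\subsection{Darcy's law with inertia}
With gravity pointing upward, as in \cite{JK}, we consider on $\R^2$
\begin{equation}\label{DB}\tag{DB}
\p_tv+v\cdot\nabla v+\kappa v=-\nabla p+(0,\rho),\qquad \p_t\rho+v\cdot\nabla\rho=0,\qquad \dv v=0 .
\end{equation}
Dropping $\p_tv+v\cdot\nabla v$ gives Darcy's law and the incompressible porous medium (IPM) equation. Writing $v=u$ and $\rho=N^2x_2+N\theta$, where $N$ is the buoyancy frequency, we obtain for $U=(u,\theta)$
\begin{equation}\label{SDB}\tag{SDB}
\p_tu+u\cdot\nabla u+\kappa u=-\nabla P+(0,N\theta),\qquad \p_t\theta+u\cdot\nabla\theta=-Nu_2,\qquad \dv u=0 .
\end{equation}

\subsubsection{The goal of this study}
For IPM, a rescaling of time shows that the threshold is proportional to the slope $N^2$. However, IPM relaxes at the rate $N^2/\kappa$, and inertia is negligible only if this rate is small compared with $\kappa$. Strong stratification at fixed friction therefore lies outside the range of Darcy's law. Our goal is to find the threshold in that regime, where internal waves are present. They help stability through dispersion, and they destroy it through resonance.

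\subsection{Previous results}
The stability of the linear profile for IPM goes back to Elgindi \cite{El}. Our starting point is the following quantitative version, stated here for linear profiles.

\begin{theorem}[M. J. Jo and J. Kim \cite{JK}]
Let $m\ge4$ be an integer. If $\|\rho_0-N^2x_2\|_{H^m(\R^2)}\le c_mN^2$, then the IPM solution is global and $\|\rho(t)-N^2x_2\|_{L^\infty}\to0$.
\end{theorem}

The regularity has since been lowered to $H^{2+}$ \cite{BJPW,BCSW,LL}. For \eqref{DB}, small-data stability and the relaxation to IPM are studied in \cite{CCL,Wan,KL,BCP,Dam}. To our knowledge the dependence of the threshold on large $N/\kappa$ was not known. Without friction, dispersion extends the lifespan of data of size $\eps$ to $\eps^{-4/3}$ \cite{EW,JKo}, and to $\eps^{-2}$ for localized data \cite{JW}. The subharmonic instability of internal waves is classical in physics; for rigorous results see \cite{BMP,BFM}.

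Blow-up through a cascade of oscillatory layers was introduced for forced IPM by C\'ordoba and Mart\'inez-Zoroa \cite{CM}; see also \cite{ABC,AB}. Unforced blow-up from smooth data is now known for the Euler equations \cite{OAI}, for IPM \cite{Zh,Dai}, and for the undamped Boussinesq equations, by Chen, Hou and Xiang \cite{CHX} and by Shao, Wei and Zhang (see \cite[Theorem 1.4]{SWZ}). These theorems do not concern small Sobolev disturbances of a stable profile.

\subsection{Summary of main results}
\begin{itemize}
\item \textbf{Large disturbances are stable.} At fixed friction, the admissible size of $U_0$ grows like $N^{1/4}\log N$. In particular, any given $U_0\in H^m$ is global and decays once $N$ is large.
\item \textbf{The threshold is sharp, including the logarithm.} Our upper and lower bounds differ by a constant factor.
\item \textbf{The transition is to blow-up.} The threshold for global regularity and the threshold for asymptotic stability have the same order.
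\item \textbf{Inertia changes the exponent.} In units of density the threshold is $Ng$. This is the power $5/8$ of the slope, times a logarithm, while for IPM it is the power $1$.
\end{itemize}

\section{Main results}

\subsection{Notations}
We write $\nabla^\perp=(-\p_2,\p_1)$, $\{f,h\}=\p_1f\p_2h-\p_2f\p_1h$, $\T=\R/2\pi\mathbb Z$ and $\Omega=\xi_1/|\xi|$. A dot denotes $\p_t$. Velocity data are divergence free. The constants $c,C$ change from line to line. They may depend on $m$ in Section~\ref{s4}, and are absolute in Sections~\ref{s3} and~\ref{s5}.

\subsection{Statements}
\begin{maintheorem}[Asymptotic stability below the threshold]\label{T1}
Let $m\ge4$ be an integer. There are $c_0,C_0,N_0>0$, depending only on $m$, with the following property. If $\kappa>0$, $N\ge N_0\kappa$ and
\[
\eps:=\|U_0\|_{H^m}\le c_0\,\kappa^{3/4}N^{1/4}\log(N/\kappa),
\]
then \eqref{SDB} has a unique solution $U\in C([0,\infty);H^m)$. It satisfies
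\[
\sup_{t\ge0}\|U(t)\|_{H^m}\le C_0\,\eps\exp\big(C_0\eps\kappa^{-3/4}N^{-1/4}\big),\qquad \lim_{t\to\infty}\|U(t)\|_{H^s}=0\quad(s<m).
\]
\end{maintheorem}

\begin{maintheorem}[Blow-up above the threshold]\label{T2}
Let $m\ge4$ be an integer. There are $C_0,N_0>0$, depending only on $m$, such that whenever $\kappa>0$ and $N\ge N_0\kappa$ there is $u_0\in C_c^\infty(\R^2)$ with
\[
\|u_0\|_{H^m}\le C_0\,\kappa^{3/4}N^{1/4}\log(N/\kappa)
\]
for which the solution of \eqref{SDB} with data $(u_0,0)$ has lifespan $T_*\le1/\kappa$. In particular $\int_0^{T_*}\|\nabla U\|_{L^\infty}\,dt=\infty$.
\end{maintheorem}

\begin{remark}
The substitution $U(t,x)=N\widetilde U(Nt,x)$ replaces $(N,\kappa)$ by $(1,\kappa/N)$. From now on $N=1$, $\kappa$ is small, and the threshold is $\kappa^{3/4}\log(1/\kappa)$.
\end{remark}

\begin{remark}
Theorem~\ref{T2} exhibits one singular datum. It does not assert that typical data of that size blow up. We do not treat periodic or bounded domains.
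\end{remark}

\subsection{Strategy for proofs}
The waves that disperse most slowly are vertical beams. A beam of width $1$ and length $\kappa^{-1/2}$ survives for the whole damping time $1/\kappa$. If its $H^m$ norm is $\eps$, its amplitude is $\eps\kappa^{1/4}$, so it amplifies short waves by $\exp(c\eps\kappa^{-3/4})$. The threshold is the size at which this factor becomes a large power of $1/\kappa$.

For Theorem~\ref{T1} we combine the anisotropic energy estimate of \cite{El,JK} with Strichartz estimates, in the spirit of \cite{JKo}. To reach the logarithm, the energy must be allowed to grow by a small power of $1/\kappa$. We can afford this because the nonlinearity gains a power of $\kappa$ whenever it feeds the beams.

For Theorem~\ref{T2} the beam starts an infinite cascade of waves. The scheme of seeding every wave at $t=0$ and correcting it to an exact solution comes from \cite{OAI,Zh}. Steering a wave so that its vorticity returns to zero is the mechanism of \cite{AB,CHX}, as described in \cite{SWZ}. Earlier phases are also kept as independent variables in \cite{SWZ}. The constructions in \cite{OAI,Zh,SWZ} solve a two-point problem in time for the corrections, and our time interval is too long for its coercivity. We solve all corrections forward in time. Two facts make this possible. The parent wave acts in a triangular way on the mean flow of its child. And the growth rate $0.32\ldots$ of the first wave exceeds half of the rate $0.5$ allowed by the energy estimate, both in units of the beam amplitude.

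\section{Preliminaries}\label{s3}

\subsection{Existence of local-in-time solutions}
We use the standard local theory \cite{CN,MB}, on which the linear terms in \eqref{SDB} have no effect. Data in $H^m$, $m\ge3$, generate a unique maximal solution. The lifespan $T_*$ is lower semicontinuous in the data, and the solution depends continuously on the data on compact subintervals of $[0,T_*)$. If $T_*<\infty$, then $\int_0^{T_*}\|\nabla U\|_{L^\infty}dt=\infty$.

\subsection{Lagrangian formulation}
The rest of this section is used only for Theorem~\ref{T2}. Let $\theta_0=0$, and write the flow map as $X=X_1+iX_2$. Then $\rho\circ X=y_2$, so $(\p_1\rho)\circ X=-\p_1X_2$. Also $\{\dot X,\bar X\}=(\curl u)\circ X$. With $\mathcal If=\int_0^te^{-\kappa(t-t')}f\,dt'$ and $\omega_0=\curl u_0$, the vorticity equation becomes
\begin{equation}\label{Lag}
\mathcal F(X):=\{\dot X,\bar X\}+\mathcal I\,\p_1\im X=e^{-\kappa t}\omega_0,\qquad \nabla X|_{t=0}=(1,i).
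\end{equation}
Only $\nabla X$ appears here, and we identify maps with their gradients. The Jacobian $J=\{X_1,X_2\}$ obeys $\dot J=-\im\mathcal F(X)$, so $J=1$ for solutions. We have
\[
\mathcal F(X+h)=\mathcal F(X)+\cL_Xh+\{\dot h,\bar h\},\qquad \cL_Xh:=\{\dot h,\bar X\}+\{\dot X,\bar h\}+\mathcal I\,\p_1\im h .
\]

We also study \eqref{Lag} on $\R^2\times\T^l$ with $l\le2$. Each phase $\phi_j$ comes with a frequency $\lambda_j\ge1$ and a direction $n_j=(1,\mu_j)$, $\mu_j\in[1,2]$. The gradient $\nabla=(\p_1,\p_2)$ then means $\nabla_y+\sum\lambda_jn_j\p_{\phi_j}$. Setting $\phi_j=\lambda_jn_j\cdot y$ turns a solution into a solution with one phase fewer. We call this \emph{collapsing} $\phi_j$. A solution without phases is \emph{planar}. We write $D_\mu=\p_2-\mu\p_1$.

\subsection{Gevrey norms and the linearized operator}
Let $\Xi$ be the Fourier variable of $\R^2\times\T^l$. Let $\|f\|_r$ and $|f|_r$ be the $L^2$ and $L^1$ norms of $e^{r|\Xi|^{2/3}}\hat f$; in the second case $\hat f$ may be a measure. For $0<\varsigma\le r\le r_0\le1$,
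\begin{gather}
|fh|_r\le|f|_r|h|_r,\qquad \|fh\|_r\le|f|_r\|h\|_r,\qquad \|fh\|_r\le Cr^{-3}\|f\|_r\|h\|_r,\label{G1}\\
|f|_{r-\varsigma}\le C\varsigma^{-3}\|f\|_r,\qquad \|\nabla_{y,\phi}f\|_{r-\varsigma}\le C\varsigma^{-3/2}\|f\|_r,\label{G2}\\
\|[e^{r|D|^{2/3}},h]f\|_0\le (r/r_0)|h|_{r_0}\|f\|_r.\label{G3}
\end{gather}
The last bound in \eqref{G1} uses $(a+b)^{2/3}\le a^{2/3}+\frac23b^{2/3}$ for $b\le a$. The bound \eqref{G3} uses $e^{rx}-1\le(r/r_0)e^{r_0x}$.

On a time interval $[0,T]$ put $[f]_r=\sup_t\sum_{j\le2}|\p_t^jf|_r$. For a weight $W(t)>0$ put
\[
\|f\|^{(k)}_{W,r}=\sup_tW^{-1}\sum_{j\le k}\|\p_t^jf\|_r .
\]
The space $\mathcal X_{W,r}$ consists of the $h$ with $\nabla h|_{t=0}=0$, normed by $\|\nabla h\|^{(2)}_{W,r}$. The space $\mathcal Y_{W,r}$ is normed by $\|f\|^{(1)}_{W,r}$. Operators are real linear.

\begin{lemma}\label{inv}
Let $P$ be large, $T\le P$, $\nabla X|_{t=0}=(1,i)$, $[\nabla X]_{r_0}\le P$ and $\frac12\le J\le2$. Let $0\le r\le r_0P^{-C}$.
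\begin{enumerate}
\item[(a)] $\cL_X:\mathcal X_{W,r}\to\mathcal Y_{W,r}$ is invertible, and $\|\cL_X^{-1}\|\le P^C$ for $W=e^{P^3t}$.
\item[(b)] If $W=e^{\Lambda t}$, $\Lambda\ge0$, and $\|\cL_X^{-1}\|\le P$ at radius $0$, then $\|\cL_X^{-1}\|\le2P$ at radius $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be the real Jacobian matrix of $X$. Pointwise,
$J^{-1}|\{V,\bar X\}|^2=J|F^{-T}\nabla V|^2+i\{V,\bar V\}$.
The last term has integral zero by Plancherel's theorem. Applying this to $e^{r|D|^{2/3}}V$ and using \eqref{G3}, we get
\begin{equation}\label{ell}
\|\nabla V\|_r\le CP\|\{V,\bar X\}\|_r .
\end{equation}
At $t=0$ the map $\nabla V\mapsto\{V,\bar X\}$ is an isometric bijection. By \eqref{ell} and continuity in $t$, it is bijective for all $t$. Hence $\cL_Xh=f$ is a Volterra equation, and
\[
\|\nabla\dot h\|_r\le CP\|f\|_r+CP^2\sup_{t'\le t}\|\nabla h(t')\|_r .
\]
This bounds $\nabla h$ and $\nabla\dot h$. Differentiating the equation in time and using \eqref{ell} bounds $\nabla\ddot h$, which proves (a). For (b), apply the estimate at radius $0$ to $e^{r|D|^{2/3}}h$ and absorb the commutators by \eqref{G3}.
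\end{proof}

\begin{lemma}\label{ident}
Let $u_0\in C_c^\infty$, and let $X$ be a planar solution of \eqref{Lag} with $\nabla X-(1,i)\in C^1([0,T];L^2\cap L^\infty)$. Then the solution of \eqref{SDB} with data $(u_0,0)$ is smooth on $[0,T]$, and its flow map has gradient $\nabla X$.
\end{lemma}
\begin{proof}
As long as the flow map $\widetilde X$ exists, $h=X-\widetilde X$ solves $\{\dot h,\bar X\}+\{\p_t\widetilde X,\bar h\}+\mathcal I\p_1\im h=0$. So $\nabla h=0$ by \eqref{ell} at radius $0$ and Gr\"onwall's inequality. Since $\nabla X$ and $\nabla\dot X$ control $\nabla U$, the continuation criterion applies.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{s4}
Let $f^\flat$ be the Fourier restriction of $f$ to the slow sector $|\Omega|\le\kappa$, and let $f^\sharp=f-f^\flat$. Let $\Pi$ be the Fourier restriction to $|\xi_2|\le\kappa^{1/3}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{bern}
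\|f^\flat\|_{L^\infty}\le C\kappa^{1/2}\|f\|_{H^2}.
\end{equation}
We put $\cE=\|U\|_{H^m}$, $\cD=\|u\|_{H^m}+\|\p_1\theta\|_{H^{m-1}}$, and
\[
a_0=\|\Pi U^\sharp\|_{W^{1,\infty}},\qquad a_1=\|(1-\Pi)U^\sharp\|_{W^{1,\infty}}+\|u_2^\flat\|_{W^{1,\infty}},\qquad a=a_0+a_1 .
\]

\subsection{Energy inequality}
\begin{proposition}\label{energy}
If $\cE\le c\kappa^{1/2}$ on $[0,T]$, then
$\displaystyle\sup_{[0,T]}\cE^2+\kappa\int_0^T\cD^2\le C\eps^2\exp\Big(C\int_0^Ta\Big)$.
\end{proposition}
\begin{proof}
By approximation we may assume that $U$ is smooth. Call an integral $\int\p^\beta F\,\p^\gamma G\,H$ \emph{good} if the following hold: $F,G$ are components of $\nabla U$; $|\beta|+|\gamma|\le m-1$; $H$ is a derivative of $U$ of order at most $m$; and two of $\|F\|_{H^{m-1}}$, $\|G\|_{H^{m-1}}$, $\|H\|_{L^2}$ are at most $C\cD$. We have
\[
\|\p^\beta F\p^\gamma G\|_{L^2}\le C\big(\|F\|_{L^\infty}\|G\|_{H^{m-1}}+\|G\|_{L^\infty}\|F\|_{H^{m-1}}\big),
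\]
and $\|F\|_{L^\infty}\le Ca+C\kappa^{1/2}\|F\|_{H^2}$ by \eqref{bern}. Hence a good term is at most $Ca\cE^2+C\kappa^{1/2}\cE\cD^2$.

The $H^m$ estimate reads
\[
\tfrac12\tfrac{d}{dt}\cE^2+\kappa\|u\|_{H^m}^2=-\sum_{|\alpha|\le m}\int[\p^\alpha,u\cdot\nabla]U\cdot\p^\alpha U .
\]
All terms on the right are good, except possibly
$\int\p_2^ju_2\,\p_2^{k-j+1}\theta\,\p_2^k\theta$ with $1\le j\le k\le m$. For $j=1$ this is at most $Ca\cE^2$. For $j\ge2$ we use $\p_2u_2=-\p_1u_1$ and integrate by parts. The term becomes
\[
\int\p_2^{j-1}u_1\,\p_1\p_2^{k-j+1}\theta\,\p_2^k\theta-\int\p_2\big(\p_2^{j-1}u_1\,\p_2^{k-j+1}\theta\big)\,\p_1\p_2^{k-1}\theta,
\]
which is a sum of good terms.

Next, $\omega=\curl u$ solves $\p_t\omega+u\cdot\nabla\omega+\kappa\omega=\p_1\theta$. The top-order transport terms cancel in the pairing with $\p_1\theta$, and we find
\[
\tfrac{d}{dt}\langle\omega,\p_1\theta\rangle_{H^{m-1}}\ge\|\p_1\theta\|_{H^{m-1}}^2-C\|u\|_{H^m}\cD-C\cE\cD^2 .
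\]
So $\widetilde\cE=\cE^2-c\kappa\langle\omega,\p_1\theta\rangle_{H^{m-1}}$ is comparable to $\cE^2$ and satisfies $\frac d{dt}\widetilde\cE+c\kappa\cD^2\le Ca\widetilde\cE$. Gr\"onwall's inequality finishes the proof.
\end{proof}

\subsection{Linear decay estimates}
Time norms in this section are taken over $(0,\infty)$, or over the interval of existence.

\begin{lemma}\label{lin}
Let $U$ solve the linearization of \eqref{SDB}, with $\|U_0\|_{H^3}=1$. Then $\|U(t)\|_{H^3}$ decreases to $0$, and
\begin{gather*}
\|a_0\|_{L^1}\le C\kappa^{-3/4},\qquad \|a_1\|_{L^1}\le C\kappa^{-7/10},\qquad \|U^\sharp\|_{L^1H^3}\le C\kappa^{-1},\\
\|u_2\|_{L^{5/4}H^3}\le C\kappa^{-4/5},\qquad \|U^\flat\|_{L^5W^{1,\infty}}\le C\kappa^{3/10}.
\end{gather*}
\end{lemma}
\begin{proof}
Write $\hat u=b\,\xi^\perp/|\xi|$. Then $\hat u_2=\Omega b$, $\dot b=-\kappa b+\Omega\hat\theta$ and $\p_t\hat\theta=-\Omega b$. Differentiating $|b|^2+|\hat\theta|^2-\frac{\kappa\Omega}{\kappa^2+\Omega^2}\re(b\bar{\hat\theta})$ gives
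\[
|\hat U(t)|\le Ce^{-c\min(\kappa,\Omega^2/\kappa)t}|\hat U_0| .
\]
This proves the decay to $0$ and the bound for $U^\sharp$ in $L^1H^3$.

\emph{Slow modes.} Put $z=\Omega/\kappa\in[-1,1]$ and $\tau=\kappa t$. The equation for $b$ gives $|\hat u_2|\le C\kappa(e^{-\tau}+z^2e^{-cz^2\tau})|\hat U_0|$. Taking the supremum in $z$, and adding the fast modes, we get $\|u_2\|_{H^3}\le C(1+\tau)^{-1}$. The angular measure is comparable to $\kappa\,dz$, so the Cauchy--Schwarz inequality gives
\[
\|u_2^\flat\|_{W^{1,\infty}}\le C\kappa^{3/2}(1+\tau)^{-5/4},\qquad \|U^\flat\|_{W^{1,\infty}}\le C\kappa^{1/2}(1+\tau)^{-1/4}.
\]

\emph{Fast modes.} Let $f$ have Fourier support in $|\xi|\sim\lambda$, $|\xi_2|\ge\varsigma|\xi|$. The $TT^*$ kernel of $e^{\pm it\Omega(D)}$ on such functions is
\[
\lambda^2\int_{|\sin\vartheta|\ge\varsigma}e^{\pm it\cos\vartheta}G\big(\lambda x\cdot(\cos\vartheta,\sin\vartheta)\big)\,d\vartheta
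\]
with a fixed Schwartz function $G$. The amplitude has bounded variation in $\vartheta$, uniformly in $x$. By van der Corput's lemma the kernel is at most $C\lambda^2\min(1,|t|^{-1/2},|\varsigma t|^{-1})$. On an interval $I$ of length $1/\kappa$, the $TT^*$ argument in $L^2(I;L^\infty)$ and H\"older's inequality give
\[
\|e^{\pm it\Omega(D)}f\|_{L^1(I;L^\infty)}\le C\lambda\min\big(\kappa^{-3/4},\ (\kappa\varsigma)^{-1/2}\log^{1/2}(1/\kappa)\big)\|f\|_{L^2}.
\]
On the range of $1-\Pi$ we may take $\varsigma=c\kappa^{1/3}/\lambda$. Summing over dyadic $\lambda$, we see that the undamped flow maps $H^3$ to $L^1(I;W^{1,\infty})$ with norm $C\kappa^{-3/4}$. On the range of $1-\Pi$ the norm is $C\kappa^{-7/10}$. Finally, on $I_j=[j/\kappa,(j+1)/\kappa]$ we treat $\kappa u^\sharp$ as a force. Both this force in $L^1(I_j;H^3)$ and $U^\sharp(j/\kappa)$ in $H^3$ have size $Ce^{-cj}$. We sum over $j$.
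\end{proof}

\subsection{Proof of the global existence and convergence of solutions}
Let $\cN(U,U')=u\cdot\nabla U'$ and $\cN=\cN(U,U)$. The Leray projection commutes with all our multipliers, and we omit it. Put $\eps_1=\kappa^{-1/200}\eps$. Since $\kappa$ is small, $\eps_1\le\kappa^{0.74}$. Suppose that on $[0,T]$
\begin{equation}\label{boot}
\sup\cE+\kappa^{1/2}\|\cD\|_{L^2}+\|\cN\|_{L^1H^3}\le\eps_1 .
\end{equation}
By Duhamel's formula, the five bounds of Lemma~\ref{lin} hold for $U$ with an extra factor $2\eps_1$. In the bound for $a_0$ this factor can be replaced by $\eps+\|\Pi\cN\|_{L^1H^3}$.

Let $V=\Pi U^\sharp$. We estimate $u\cdot\nabla u$, $u_1\p_1\theta$ and $u_2\p_2\theta$ separately, by the tame product estimate and \eqref{bern}. This gives
\begin{equation}\label{NN}
\|\cN\|_{H^3}\le Ca\cE+C\kappa^{1/2}\cD^2+C\|u_2\|_{H^3}\|U^\flat\|_{W^{1,\infty}} .
\end{equation}
The last two terms have time integral at most $C\kappa^{-1/2}\eps_1^2$. The same estimate holds for $\cN(U-V,U-V)$, with $a_1$ in place of $a$. So this term has norm at most $C\kappa^{-7/10}\eps_1^2$ in $L^1H^3$.

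Each remaining term of $\Pi\cN$ has $V$ as one argument. Since the output also has $|\xi_2|\le\kappa^{1/3}$, we may restrict the other argument to $|\xi_2|\le2\kappa^{1/3}$. For two fields $Y=(y,\cdot)$ and $Y'$ with such Fourier support, $|\hat y_1|\le|\xi_2||\xi|^{-1}|\hat y|$ implies $\|\langle\xi\rangle^3\hat y_1\|_{L^1}\le C\kappa^{1/3}\|y\|_{H^3}$. Therefore
\[
\|y_1\p_1Y'\|_{H^3}+\|y_2\p_2Y'\|_{H^3}\le C\kappa^{1/3}\|y\|_{H^3}\big(\|\p_1Y'\|_{H^3}+\|Y'\|_{H^3}\big).
\]
The remaining terms are thus at most $C\kappa^{1/3}(\cD^2+\|V\|_{H^3}\cE)$, whose integral is at most $C\kappa^{-2/3}\eps_1^2$. Altogether
\[
\|\Pi\cN\|_{L^1H^3}\le C\kappa^{-7/10}\eps_1^2\le\eps,\qquad\text{and so}\qquad \int_0^Ta\le C\kappa^{-3/4}\eps\le Cc_0\log(1/\kappa).
\]
For small $c_0$, Proposition~\ref{energy} bounds the first two terms of \eqref{boot} by $C\eps\exp(C\kappa^{-3/4}\eps)\le C\kappa^{-1/400}\eps$. Then \eqref{NN} gives $\|\cN\|_{L^1H^3}\le C\kappa^{-1/400}\log(1/\kappa)\eps$. This improves \eqref{boot}. By continuity the solution is global and obeys the stated bound.

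Since $\cN\in L^1H^3$ and the linear semigroup tends strongly to $0$, Duhamel's formula gives $\|U(t)\|_{H^3}\to0$. Interpolation covers all $s<m$. \qed

\section{Proof of Theorem~\ref{T2}}\label{s5}
We choose a small absolute constant $\eta$, then a large $K=K(m)$, and then take $\kappa$ small. Set
\[
T_0=\eta/\kappa,\qquad L=\kappa^{-1/2},\qquad \delta=K\kappa\log(1/\kappa).
\]
Fix $\chi\in C_c^\infty((-1,1);[0,1])$ of Gevrey class $5/4$ with $\chi=1$ on $[-\frac12,\frac12]$. Let $\psi$ be a multiple of a translate of $\chi$ with $\psi''(0)=\max|\psi''|=1$. The beam has stream function $\psi_0=\delta\psi(y_1)\chi(y_2/L)$, and
\begin{equation}\label{size}
\|\nabla^\perp\psi_0\|_{H^m}\le C_m\delta L^{1/2}=C_mK\kappa^{3/4}\log(1/\kappa).
\end{equation}

\subsection{The beam}
\begin{lemma}\label{beam}
There is a planar solution $X_0=y_1+iy_2+Z$ of \eqref{Lag} on $[0,T_0]$ with $\omega_0=\Delta\psi_0$ and
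\[
\big[\nabla Z-\big(i\delta\psi''(y_1)\chi(y_2/L)\sin t,\,0\big)\big]_{1/2}\le C\eta\delta,\qquad \|\nabla Z\|^{(2)}_{1,0}\le1 .
\]
\end{lemma}
\begin{proof}
View $Z$ as a vector field. Let $A=\curl Z$, $B=\dv Z$, $q=\re\{\dot Z,\bar Z\}$ and $\Omega'=\xi_2/|\xi|$. Then \eqref{Lag} says that $B=-\{Z_1,Z_2\}$ and, on the Fourier side,
\begin{equation}\label{ABsys}
\dot A=\omega-q,\qquad \dot\omega=-\kappa\omega-\Omega^2A-\Omega\Omega'B,\qquad (A,\omega)|_{t=0}=(0,\omega_0).
\end{equation}
Let $(A_{\rm l},\omega_{\rm l})$ be the solution with $q=B=0$. The homogeneous flow does not increase $|\Omega A|^2+|\omega|^2$. Hence $|A-A_{\rm l}|+|\omega-\omega_{\rm l}|\le C\int_0^t(|q|+|B|)$. The difference $E=A_{\rm l}-\omega_0\sin t$ solves $\ddot E+E=-\kappa\dot A_{\rm l}+\Omega'^2A_{\rm l}$. Using this for $|\Omega|\ge\frac12$, and $|A_{\rm l}|\le t|\omega_0|$ otherwise, we get
\begin{equation}\label{linerr}
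\sum_{j\le2}|\p_t^jE|\le C(1+t)(\kappa+\Omega'^2)|\omega_0| .
\end{equation}

For $\varrho\in[1,2]$ define
\[
\|f\|_\varrho^*=\|G\|_{L^1}+L^{-1/2}\|G\|_{L^2},\qquad G(\xi_2)=e^{\varrho|L\xi_2|^{2/3}}\|e^{|\xi_1|^{2/3}}\hat f\|_{L^2_{\xi_1}} .
\]
This is an algebra norm up to a constant, and it controls $|f|_{1/2}$ and $L^{-1/2}\|f\|_{L^2}$. Since $\|\Omega'\|_{L^2_{\xi_1}}=(\pi|\xi_2|)^{1/2}$, Young's inequality gives, for $\varrho<\varrho'$,
\[
\|\{f,h\}\|^*_\varrho\le CL^{-1/2}(\varrho'-\varrho)^{-3/4}\|\nabla f\|^*_{\varrho'}\|\nabla h\|^*_{\varrho'} .
\]
We work with the norm $\sup_t\sum_{j\le2}\|\p_t^j\nabla Z\|^*_{2-t/T_0}$. We use the last bound for the brackets under the time integral, and the algebra property for the others. The quadratic part of the fixed-point map then has norm at most $C(1+T_0L^{-1/2})$. Since $\kappa T_0=T_0L^{-2}=\eta$, \eqref{linerr} shows that the linear part is $\sin t\,\nabla\nabla^\perp\psi_0+O(\eta\delta)$. Finally $\delta(1+T_0L^{-1/2})\to0$ as $\kappa\to0$, so the contraction principle applies.
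\end{proof}

\begin{lemma}\label{growth}
Let $T\le T_0$ and $W=e^{0.6\delta t}$. On $\R^2\times\T$, for any phase, $\|\cL_{X_0}^{-1}\|\le\kappa^{-C}$ at radius $0$.
\end{lemma}
\begin{proof}
After the shear $\phi\mapsto\phi-\lambda n\cdot y$, the variable $\phi$ is a parameter. All $L^2$ norms below include it.

First suppose that $f$ has Fourier support in $|\xi|\le\kappa^{C}$. Solve $\cL h=f$ for the rest state $Z=0$. As in \eqref{ABsys}, this is a Fourier multiplier of norm at most $CT_0^2$. The error $\{\dot h,\bar Z\}+\{\dot Z,\bar h\}$ is controlled by $\nabla h$ in $L^\infty_yL^2_\phi$ and $\nabla Z$ in $L^2$. By Bernstein's inequality its norm is at most half that of $f$, if $C$ is large. By a Neumann series it remains to treat $f$ supported in $|\xi|\ge\kappa^C$. At the cost of a factor $\kappa^{-C}$, we then control $f$ and $\dot f$ in $L^2\cap\dot H^{-1}$.

For any map $X$, with Eulerian fields $u=\dot X\circ X^{-1}$, $\omega=\curl u$ and $\rho=y_2\circ X^{-1}$, we have
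\[
\im\mathcal F=-J(\dv u)\circ X,\qquad (\p_t+\kappa)\re\mathcal F=J\big(\p_t\omega+\dv(u\omega)+\kappa\omega-\p_1\rho\big)\circ X .
\]
Both vanish for $X_0$, which is a classical flow by Lemma~\ref{ident}. Let $v,\vartheta$ be the first variations of $u,\rho$ in the direction $h$, and let $D_t=\p_t+u\cdot\nabla$. Then $\cL_{X_0}h=f$ is equivalent to
\begin{gather*}
\dv v=-\im f\circ X_0^{-1},\qquad D_t\vartheta+v\cdot\nabla\rho=0,\\
(D_t+\kappa)\curl v+\dv(\omega v)-\p_1\vartheta=((\p_t+\kappa)\re f)\circ X_0^{-1},
\end{gather*}
with $\curl v(0)=\re f(0)$ and $\vartheta(0)=0$. Let $\tilde v$ be the divergence-free part of $v$. Then $Y=(\tilde v,\vartheta)$ solves the linearization of \eqref{SDB} at $(u,\theta)$. Its data and force are bounded in $H^1$ by the $L^2\cap\dot H^{-1}$ norms of $f$ and $\dot f$.

By Lemma~\ref{beam}, $|\nabla^2(u,\theta)|\le C\delta$ and $|(\p_1u_2,\p_1\theta)|\le(1+C\eta)\delta$. All other first derivatives of $(u,\theta)$ are $O(\eta\delta)$. Consequently
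\[
|Y\cdot(\tilde v\cdot\nabla)(u,\theta)|\le\delta|\tilde v_1|\,|(\tilde v_2,\vartheta)|+C\eta\delta|Y|^2\le(\tfrac12+C\eta)\delta|Y|^2 .
\]
Use the norm with square $\|Y\|^2+\eta^{1/2}\|\p_2Y\|^2+\eta\|\p_1Y\|^2$. The commutators then add only $C\eta^{1/4}\delta$ to the growth rate, which stays below $0.6\delta$. Finally $h=F\int_0^tF^{-1}(v\circ X_0)\,dt'$, with $F$ the Jacobian matrix of $X_0$. This bounds $\nabla h$ and $\nabla\dot h$, and \eqref{ell} bounds $\nabla\ddot h$.
\end{proof}

\subsection{The amplitude equations}
Let $X$ be a solution and $n=(1,\mu)$. At the origin put $\alpha(t)=\p_1X$ and $\zeta(t)=D_\mu X$, so that $\im(\bar\alpha\zeta)=J=1$. At leading order in $\lambda$, the wave $h=\lambda^{-1}s\zeta\sin(\lambda n\cdot y)$ with real $s$ solves the linearized equation if
\begin{equation}\label{amp}
\dot s=w/|\zeta|^2,\qquad \dot w=-\kappa w-s\im\zeta,\qquad s(0)=0 .
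\end{equation}

A \emph{path} is a pair $(\alpha,\zeta)\in C^2([0,T];\mathbb C^2)$ with $\im(\bar\alpha\zeta)=1$ and $1\le T\le1/\kappa$. Its \emph{amplitude} is a nonzero solution $\bv=(s,w)$ of \eqref{amp}. We normalize $s(T)=1$. We speak of a \emph{$P$-path} if $T$ and the $C^2$ norms are at most $P$, and $|\bv(t')|\le P|\bv(t)|$ for $t'\le t$. A $P$-path has a \emph{return of defect $d>0$} if
\begin{equation}\label{ret}
\begin{gathered}
\im\zeta(T)=0,\qquad \im\dot\zeta(T)\le-1/P,\qquad w(T)=-d,\\
s(t)\le1+Pd-P^{-1}\min(1,T-t)^3\quad\text{on }[0,T].
\end{gathered}
\end{equation}

\begin{lemma}\label{prop}
For a $P$-path, the propagator of \eqref{amp} from $t'$ to $t\ge t'$ has norm at most $P^C|\bv(t)|/|\bv(t')|$.

Suppose also that the path has a return of defect $d\le1$ and extends to $[0,T+d]$ with the same $C^2$ bound. Then every path within $dP^{-C}$ of it in $C^2$ is a $3P$-path with a return of defect in $[d/2,2d]$, on an interval $[0,\widetilde T]$ with $|\widetilde T-T|\le d$. The two amplitudes are comparable within a factor $2$.
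\end{lemma}
\begin{proof}
In the frame $(\bv,\bv^\perp)/|\bv|$ the system is triangular. Its diagonal entries are $\frac d{dt}\log|\bv|$ and $-\kappa-\frac d{dt}\log|\bv|$. Integrating gives the first claim. By Duhamel's formula, a change of size $\epsilon\le P^{-C}$ in the coefficients changes the solution by at most $P^C\epsilon|\bv(t)|$. The simple zero of $\im\zeta$ moves by at most $P^C\epsilon$. This gives the second claim.
\end{proof}

\begin{lemma}[Subharmonic resonance]\label{psi}
Consider the path of $X_0$ with $\mu=\sqrt3$. There is $T_1\in[T_0-20,T_0]$ such that, with $s(T_1)=1$,
\[
w(T_1)=0,\qquad s(t)\le1-c\min(\delta,(T_1-t)^2),\qquad |\bv(t')|\le Ce^{-0.31\delta(t-t')}|\bv(t)|
\]
for $t'\le t\le T_1$.
\end{lemma}
\begin{proof}
We have $\zeta=-\sqrt3+i(1-\sqrt3\,\delta\sin t)+O(\eta\delta)$ in $C^2$, and $\kappa\le\eta\delta$. Let $I=(|\zeta|^2\im\zeta)^{1/4}$ and $\Gamma=\frac{3\sqrt3}{16}\delta>0.32\delta$. Then $\dot I/I=-2\Gamma\cos t+O(\eta\delta)$. Take $w(0)>0$ and write $w/I+iIs=\varrho e^{i(t+\varphi)/2}$ with $\varphi(0)=0$. For an absolute constant $c'$,
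\[
\dot\varrho/\varrho=2\Gamma\cos t\cos(t+\varphi)+O(\eta\delta),\qquad \dot\varphi=c'\delta\sin t-4\Gamma\cos t\sin(t+\varphi)+O(\eta\delta).
\]
Over any interval of length $2\pi$, $\varphi$ changes by $-4\pi\Gamma\sin\varphi+O(\eta\delta)$, and $\log\varrho$ changes by $2\pi\Gamma\cos\varphi+O(\eta\delta)$. Hence $\varphi=O(\eta)$, and the growth bound follows. The positive maxima of $s$ are $4\pi+O(\delta)$ apart, and each exceeds the previous one by a factor at least $1+\delta$. Let $T_1$ be the last of them.
\end{proof}

Adding the wave with amplitude $A\bv$, and then replacing $\mu$ by $\mu+\nu$, produces the \emph{successor} path
\[
\alpha_+=\alpha+As\zeta,\qquad \zeta_+=\zeta-\nu\alpha_+=k\zeta-\nu\alpha,\qquad k:=1-\nu As .
\]
We denote its amplitude by $\bv_+=(s_+,w_+)$.

\begin{proposition}\label{step}
Let $0<d_+\le d^4$. Suppose that one of the following holds, with $C$ large and $d$ small.
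\begin{enumerate}
\item[(I)] The path is that of Lemma~\ref{psi}, $T=T_1$, and $d\le\kappa^C$.
\item[(II)] The path is a $P$-path with a return of defect $d\le P^{-C}$.
\end{enumerate}
Then there are $A,\nu,T_+$ with $d^{-1}\le|A|\le d^{-3}$, $|\nu|\le d$ and $d^2\le T-T_+\le d^{1/4}$, such that the successor on $[0,T_+]$ is a $d^{-C}$-path with a return of defect $d_+$. Moreover
\[
|\bv_+(t)|\le d^{-C}e^{-0.31\delta(T_+-t)}\ \text{ in case (I)},\qquad |w_+(0)|\le\exp(-d^{-1/10})\ \text{ in case (II)}.
\]
\end{proposition}
\begin{proof}
In case (I) put $P=C/\kappa$. We argue along any sequence with $d\to0$, and pass to subsequences freely. Start $\bv_+$ from $\bv(0)$. While $k>0$ put
\[
\hat s=ks_+,\qquad \hat w=w_+/k-\nu Aws_+,\qquad j=\nu Aw/k,\qquad \iota=|k\zeta|^2/|\zeta_+|^2-1 .
\]
Then $\iota=O(P^C|\nu|/k)$ whenever this quantity is small. A direct computation gives
\begin{equation}\label{hat}
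\p_t\hat s=\frac{\hat w+\iota(\hat w+j\hat s)}{|\zeta|^2},\qquad
\p_t\hat w=-\kappa\hat w-\hat s\im\zeta+\frac{\nu\im\alpha}{k^2}\hat s-\frac{\iota j(\hat w+j\hat s)}{|\zeta|^2},
\end{equation}
with initial value $\bv(0)$. This is \eqref{amp} up to coefficients of size $P^C|\nu|(1+k^{-3})$. The ratio $f=\hat w/\hat s$ satisfies
\begin{equation}\label{ric}
\dot f=-\kappa f-\im\zeta+\frac{\nu\im\alpha}{k^2}-\frac{f^2+\iota(f+j)^2}{|\zeta|^2},\qquad \frac{w_+}{s_+}=k^2(f+j).
\end{equation}

In both cases we shall find $T_+$ with $\im\zeta_+(T_+)=0$ and $w_+(T_+)=-d_+s_+(T_+)$. In a rescaled time variable, we shall also have the following three properties, with scale factors between $d^C$ and $d^{-C}$.
\begin{itemize}
\item The ratio $s_+/s_+(T_+)$ is below $\frac12$ to the left of a fixed point.
\item From that point to $T_+$, it converges uniformly to a strictly increasing function.
\item Near $T_+$, a positive multiple of $\im\zeta_+$ converges in $C^1$ to a function with negative derivative.
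\end{itemize}
These imply \eqref{ret} for the successor with $P=d^{-C}$. Near $T_+$ one integrates \eqref{amp} twice, and elsewhere $s_+/s_+(T_+)\le1-c$.

\medskip\noindent\textbf{Case (I).} Take $\nu=-d^2$ and $\nu A=1+d^2b/2$, where $b\in[b_0,b_1]$ as in Lemma~\ref{A1}. For $t\le T-d^{1/4}$ we have $k\ge cd^{1/2}$. By Lemma~\ref{prop}, $(\hat s,\hat w)=\bv+o(|\bv|)$ there.

For $t\ge T-d^{1/4}$ put $x=(t-T)/(2d)$. Since $\zeta=i-\sqrt3+o(1)$ and $\alpha=1+o(1)$ in $C^1$, we have
\[
w=2d|x|(1+o(1)),\qquad k=\tfrac12d^2\big(x^2(1+o(1))-b\big).
\]
Fix a large $x_0$. For $x\le-x_0$ we have $\iota=O(x^{-2})$ and $dj=O(|x|^{-1})$. By \eqref{ric} and \eqref{hat}, $R=df$ satisfies
\[
R_x=O(d^2+x^{-4}+R^2),\qquad (\log\hat s)_x=O(|R|+|x|^{-3}).
\]
At the left endpoint $x=-d^{-3/4}/2$ we have $|R|\le d$. A bootstrap gives $|R|\le C(d+|x|^{-3})$, and hence $\hat s=1+o(1)+O(x^{-2})$.

On bounded $x$-intervals, with $Z=x^2-b$, we have $2d^{-2}\im\zeta_+\to Z$ in $C^1$ and $d^{-4}|\zeta_+|^2\to Z^2-\sqrt3Z+1$. Therefore $(\frac12d^2s_+,\,w_+/d)$ converges locally uniformly to a solution $(a,W)$ of \eqref{M1}. The bounds above give $a\sim x^{-2}$ and $W\sim2|x|$ as $x\to-\infty$.

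Let $T_+$ be the zero of $\im\zeta_+$ near $x=-\sqrt b$. The argument of $w_+/d+\frac i2d^2s_+$ at $T_+$, followed continuously from $x=-x_0$, is continuous in $b$. By Lemma~\ref{A1} it exceeds $\frac\pi2+c$ at $b_0$ and is less than $\frac\pi2-c$ at $b_1$. Since $d_+=o(d^3)$, we can choose $b$ so that this argument is $\frac\pi2+o(1)$ and $w_+/s_+=-d_+$. In the limit the argument increases strictly from $0$ to $\pi/2$. So $a>0$ and $W>0$ before the endpoint, and the three properties hold.

Finally, $|\bv_+|$ and $|\bv|$ are comparable on $[0,T_+]$ up to factors $d^{-C}$. This gives the $d^{-C}$-path property and the stated bound.

\medskip\noindent\textbf{Case (II).} Let $\beta=-\im\dot\zeta(T)$ and $M=|\zeta(T)|^2$. Note that $|\im\alpha(T)|=M^{-1/2}$. On $I=[T-d^{1/8},T]$ we have $s=1+o(1)$ and $\im\zeta=\beta(T-t)(1+o(1))$. Hence $w$ has a single zero $T-\tau$ in $I$, and $\beta\tau^2=2d(1+o(1))$. Put
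\[
z=1-(T-t)/\tau,\qquad S(z)=z^2(3-z)/6,\qquad H=(1-z)S,\qquad \sigma=d^{1/4}.
\]
Choose $\nu A$ so that $k=\beta\tau^3\sigma/M$ at $z=0$. Integrating \eqref{amp} from $z=0$, we find on $I$
\[
w=-\beta\tau^2S_z\,(1+o(1)),\qquad k=\beta\tau^3M^{-1}(\sigma+S)(1+o(1)).
\]
Choose $\nu$ by $\nu\im\alpha(T)=\gamma\beta^2\tau^4/M$. Here $\gamma=H(z_c)$, with $z_c\in[\frac23,z_1]$ as in Lemma~\ref{A2}. Thus $|\nu|$ equals $d^2$ up to powers of $P$, and
\begin{equation}\label{cross}
M\beta^{-2}\tau^{-4}\im\zeta_+=H-\gamma+o(1)\qquad\text{in }C^1([0,1]).
\end{equation}

For $t\le T-d^{1/8}$, \eqref{ret} gives $k\ge d^{2/5}$. By Lemma~\ref{prop}, $(\hat s,\hat w)=\bv+o(|\bv|)$ there. On $I$ we have $|\iota|\le P^C\tau/(\sigma+S)=o(1)$. Also $w^2/k\le P^Cd^{1/8}$, so $|\iota|j^2=o(|\nu\im\alpha|/k^2)$. The term $\nu\im\alpha/k^2$ is positive. Hence \eqref{ric} shows that $-1\le f\le d^{-C}$ on $I$, and $\hat s>0$ there. For $R=\tau f/M$ we obtain
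\[
R_z=o(1)+(1+o(1))\frac{\gamma}{(\sigma+S)^2}-(1+o(1))R^2,\qquad (\log\hat s)_z=(1+o(1))R+\epsilon(z),
\]
where $\int|\epsilon|\,dz\le P^C\tau/\sigma=o(1)$.

On $[-\sqrt\sigma,0]$ the source term is at least $c\sigma^{-2}$, so $R(0)\ge c/\sigma$. On $[0,1]$ the function $c/(\sigma+z^2)$ is a lower barrier for small $c$. So $R\ge c/(\sigma+z^2)$ there. It follows that $\hat s$ increases on $I$ up to a factor $2$, and that
\begin{equation}\label{gain}
\hat s(z)\le C\hat s(\tfrac12)\exp\Big(-\frac{c}{\sqrt\sigma+\max(z,0)}\Big)\qquad(z\le\tfrac12).
\end{equation}
Since $\sigma^{-1/2}=d^{-1/8}$, this gives the bound on $w_+(0)$ after normalization. It also gives the first of the three properties. The $d^{-C}$-path property follows because $|\bv_+|$ is comparable to $\hat s$ on $I$, and to $|\bv|$ before $I$, up to factors $d^{-C}$.

The Riccati equation bounds $R$ on compact subsets of $(0,1]$. So $R$ converges there to a positive solution of \eqref{M2}. Moreover
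\[
w_+/s_+=\beta^2\tau^5M^{-1}S^2\big(R-S_z/S+o(1)\big).
\]
Since $H_z<0$ on $[0.65,1]$, \eqref{cross} gives a zero $T_+$ of $\im\zeta_+$ at $z=z_c+o(1)$, which is continuous in $z_c$. By Lemma~\ref{A2}, the bracket at $T_+$ exceeds $c$ for $z_c=\frac23$ and is less than $-c$ for $z_c=z_1$. As $d_+=o(\beta^2\tau^5/M)$, we can choose $z_c$ so that $w_+/s_+=-d_+$ at $T_+$. The last part of Lemma~\ref{A2} shows that the limit of $s_+/s_+(T_+)$ is strictly increasing. The three properties hold.
\end{proof}

\subsection{Adding one wave}
Put $\chi_\ell=\chi(y_1/\ell)\chi(y_2/\ell)\chi(\phi/\ell)$ on $\R^2\times\T$.

\begin{proposition}\label{add}
There is an absolute constant $C_1$ with the following property. Let $P$ be large and
\[
T\le\min(P,1/\kappa),\quad 0\le\Lambda\le P,\quad Q\ge1,\quad r\le1/P,\quad \lambda\ge r^{-C_1},\quad \lambda_+\ge(Q\lambda)^{C_1}.
\]
Let $X_-$ be a planar solution, and $X$ a solution with one phase $\phi$ of frequency $\lambda$ and direction $n=(1,\mu)$. Let $n_+=(1,\mu_+)$. Assume the following on $[0,T]$.
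\begin{enumerate}
\item[(i)] $\nabla X=\nabla X_-+nb+e$, where $b$ has zero mean in $\phi$, $[\nabla X_-]_r+[b]_r\le P$, and $[e]_r\le\lambda^{-1/10}$.
\item[(ii)] On $\R^2\times\T$, $\|\cL_{X_-}^{-1}\|\le P$ at radius $0$ for the weight $W=e^{-\Lambda(T-t)}$.
\item[(iii)] $\bv=(s,w)\ne0$ solves \eqref{amp} with $\zeta=D_{\mu_+}X(t,0)$. The function $G=|\bv|$ satisfies $G(t')\le PG(t)\le P^2$ for $t'\le t$, and $G^2\le QW$.
\end{enumerate}
Then, for some $\ell\in[\lambda^{-1},1]$, there is a solution $X_+$ with the additional phase $\phi_+$, of frequency $\lambda_+$ and direction $n_+$. Its initial vorticity is that of $X$ plus $\Delta\psi_+$, where
\[
\psi_+=-w(0)|\lambda_+n_+|^{-2}\chi_\ell\cos\phi_+ .
\]
After collapsing $\phi$, we have $\nabla X_+=\nabla X+n_+b_++e_+$, where $b_+$ has zero mean in $\phi_+$ and
\[
b_+(t,0)=s\zeta,\qquad [b_+]_{1/\lambda}\le P^{C_1},\qquad [e_+]_{1/\lambda}\le\lambda_+^{-1/10}.
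\]
After collapsing both phases, $\nabla X_+-\nabla X\in C^2([0,T];L^2\cap L^\infty)$.
\end{proposition}
\begin{proof}
Let $\ell=r^C$ with $C$ large, so that Lemma~\ref{inv} applies at all radii up to $\ell$. We take $C_1$ so large that $1/\ell$, and every power $P^C$ below, is at most $\lambda^{1/100}$. Put $\varsigma=\lambda^{-1/4}$. We must solve
\begin{equation}\label{goal}
\cL_Xh+\{\dot h,\bar h\}=\varpi:=e^{-\kappa t}\Delta\psi_+ .
\end{equation}

\medskip\noindent\textbf{Step 1: the mean flow.} We claim that on $\R^2\times\T$, for $\varsigma\le r'\le\ell$,
\begin{equation}\label{mean}
\|\cL_X^{-1}\|_{\mathcal Y_{W,r'}\to\mathcal X_{W,r'-\varsigma}}\le P^C .
\end{equation}
By (i), $(\cL_X-\cL_{X_-})h=-\bar bD_\mu\dot h+\dot bD_\mu\bar h$, up to an operator of norm $C\lambda^{-1/10}$. The derivative $D_\mu=\p_{y_2}-\mu\p_{y_1}$ does not act on $\phi$. Split $h=h_0+h_1+h_2$, where $h_0$ is the mean in $\phi$ and $h_1$ is the part of $h-h_0$ with $y$-frequency at most $\lambda^{1/2}$. Let $\mathcal B_0,\mathcal B_1,\mathcal B_2$ be the three corresponding operators.

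The operator $\mathcal B_0$ has norm $CP$. It vanishes on functions of zero mean and takes its values among them. The operator $\cL_{X_-}$ commutes with taking the mean. Hence
\[
(\cL_{X_-}+\mathcal B_0)^{-1}=\cL_{X_-}^{-1}-\cL_{X_-}^{-1}\mathcal B_0\cL_{X_-}^{-1},
\]
and this has norm at most $CP^3$ by Lemma~\ref{inv}(b). Since $\|D_\mu h_1\|_{r'}\le C\lambda^{-1/2}\|\nabla h\|_{r'}$, we have $\|\mathcal B_1\|\le CP\lambda^{-1/2}$. By a Neumann series, $\cL_*=\cL_X-\mathcal B_2$ has an inverse of norm $CP^3$.

From radius $r'$ to radius $r'-\varsigma$, the operator $\mathcal B_2$ has norm at most $CPe^{-\varsigma\lambda^{1/3}}=CPe^{-\lambda^{1/12}}$. Lemma~\ref{inv}(a) gives $\|\cL_X^{-1}\|\le\exp(P^C)$ for the weight $W$. The identity $\cL_X^{-1}=\cL_*^{-1}-\cL_X^{-1}\mathcal B_2\cL_*^{-1}$ now proves \eqref{mean}.

\medskip\noindent\textbf{Step 2: the oscillation.} Call a function $\beta$ on $\R^2\times\T^2$ \emph{admissible} if it has zero mean in $\phi_+$ and is supported in $|y_1|,|y_2|,|\phi|\le\ell$. Let $\nabla^\circ=\nabla_y+\lambda n\p_\phi$. For $h=\lambda_+^{-1}\p_{\phi_+}^{-1}\beta$ we have
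\[
\nabla h=n_+\beta+\lambda_+^{-1}\nabla^\circ\p_{\phi_+}^{-1}\beta,\qquad \cL_Xh=\cA\beta+\mathcal R\beta,\qquad \cA\beta=\bar\zeta_X\dot\beta-\dot\zeta_X\bar\beta+\mathcal I\im\beta .
\]
Here $\zeta_X=D_{\mu_+}X$, and $\mathcal R$ collects the terms with $\lambda_+^{-1}\nabla^\circ$. Both $\cA$ and $\mathcal R$ preserve admissibility.

Let $\cA_0$ be $\cA$ with $\zeta_X$ replaced by $\zeta=\zeta_X(t,0)$. To solve $\cA_0\beta=f$ with $\beta(0)=0$, write $\beta=(\beta_1+i\beta_2)\zeta$ with real $\beta_1,\beta_2$. The imaginary part of the equation is $\p_t(|\zeta|^2\beta_2)=\im f$. The real part is then \eqref{amp} for $(\beta_1,-\mathcal I\im\beta)$, with a source. By Lemma~\ref{prop}, $\|\cA_0^{-1}f\|^{(2)}_{G,r'}\le P^C\|f\|^{(1)}_{G,r'}$. The same holds with $|\cdot|_{r'}$ in place of $\|\cdot\|_{r'}$.

On admissible functions, $\zeta_X-\zeta$ may be multiplied by $\chi_{2\ell}$. Let $z=(y,\phi)$. Writing $e^{i\Xi\cdot z}-1=i\Xi\cdot z\int_0^1e^{i\sigma\Xi\cdot z}d\sigma$, we get
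$|(e^{i\Xi\cdot z}-1)\chi_{2\ell}|_\ell\le C\ell|\Xi|e^{\ell|\Xi|^{2/3}}$.
Therefore $[\chi_{2\ell}(\zeta_X-\zeta)]_\ell\le C\ell r^{-3/2}P$. By a Neumann series, $\cA^{-1}$ obeys the same bounds as $\cA_0^{-1}$ on admissible functions, for $r'\le\ell$. Define
\[
b_+=\cA^{-1}\varpi_0,\qquad \varpi_0=e^{-\kappa t}w(0)\chi_\ell\cos\phi_+ .
\]
Then $b_+(t,0)=s\zeta$, and $[b_+]_\ell+\|b_+\|^{(2)}_{G,\ell}\le P^C$. Also $\varpi$ is admissible, and $\|\varpi-\varpi_0\|^{(1)}_{G,\ell}\le\lambda^C/\lambda_+$.

\medskip\noindent\textbf{Step 3: a finite iteration.} Write $h=h_*+\lambda_+^{-1}\p_{\phi_+}^{-1}\beta$, where $h_*$ is independent of $\phi_+$ and $\beta$ is admissible. Let $\langle\cdot\rangle$ denote the mean in $\phi_+$. Starting from $(b_+,0)$, iterate the map
\[
(\beta,h_*)\mapsto\Big(\cA^{-1}\big(\varpi-\mathcal R\beta-\{\dot h,\bar h\}+\langle\{\dot h,\bar h\}\rangle\big),\ -\cL_X^{-1}\langle\{\dot h,\bar h\}\rangle\Big)
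\]
in the norms $\|\beta\|^{(2)}_{G,r'}+\lambda_+^{1/2}\|\nabla h_*\|^{(2)}_{W,r'}$. The argument of $\cA^{-1}$ is admissible.

The bracket contains no product of two terms $n_+\beta$, because they are parallel. Take inputs of norm at most $P^C$. By \eqref{G1} and \eqref{G2}, with a loss $\varsigma$ of radius and up to factors $\lambda^C$, we have the following sizes.
\begin{itemize}
\item The $\beta$--$\beta$ terms have size $\lambda_+^{-1}G^2$, and $\mathcal R\beta$ has size $\lambda_+^{-1}G$.
\item The $\beta$--$h_*$ terms have zero mean and size $\lambda_+^{-1/2}GW$.
\item The $h_*$--$h_*$ term is independent of $\phi_+$ and has size $\lambda_+^{-1}W^2$.
\end{itemize}
Recall that $G\le P$, $W\le1$ and $G^2\le QW$. By \eqref{mean} and Step 2, the map is Lipschitz from radius $r'$ to radius $r'-2\varsigma$, with constant $\lambda^CQ\lambda_+^{-1/2}\le\lambda_+^{-1/4}$. The first increment is also at most $\lambda_+^{-1/4}$.

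We perform $\lfloor\lambda^{1/8}\rfloor$ iterations, which reduce the radius from $\ell$ to no less than $\ell/2$. The resulting $h$ satisfies $[\nabla h-n_+b_+]_{\ell/4}\le\lambda_+^{-1/5}$. Its residual in \eqref{goal} is controlled by the last increment, so it is at most $\lambda_+^{-\lambda^{1/8}/5}$ in $\mathcal Y_{1,\ell/4}$.

\medskip\noindent\textbf{Step 4: the exact solution.} The map $\widetilde X=X+h$ has $[\nabla\widetilde X]_{\ell/8}\le P^C$. Its Jacobian lies in $[\frac12,2]$, because $\dot J$ is minus the imaginary part of the residual. By Lemma~\ref{inv}(a), $\|\cL_{\widetilde X}^{-1}\|\le\exp(P^C)$ for the weight $1$ at radius $r'=\ell P^{-C}$. By \eqref{G1}, the bracket maps $\mathcal X_{1,r'}\times\mathcal X_{1,r'}$ to $\mathcal Y_{1,r'}$ with norm $Cr'^{-3}$. The contraction principle removes the residual, with a correction of norm at most $\lambda_+^{-1}$.

Collapsing $\phi$ multiplies frequencies by at most $C\lambda$. Hence $|\cdot|_{1/\lambda}$ after the collapse is at most $|\cdot|_{r'/2}$ before it. The last assertion follows from the trace theorem.
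\end{proof}

\subsection{Proof of the blow-up}
Let $B$ be a large absolute constant, and set
\[
d_q=\kappa^{B^q}\ \ (q\ge0),\qquad \lambda_q=d_{q+3}^{-1}\ \ (-1\le q\le2),\qquad \lambda_q=\exp(d_{q-1}^{-1/20})\ \ (q\ge3).
\]
For small $\kappa$ we have $\lambda_q\ge d_{q+3}^{-1}$ and $\lambda_{q+1}\ge\lambda_q^B$. The exponents $C$ below do not depend on $B$, $K$ or $q$.

We construct solutions $X_q$ on $[0,T_q]$, each with one phase of frequency $\lambda_q$ and direction $n_q=(1,\mu_q)$. With $X_{q-1}$ collapsed to a planar solution, they will satisfy the following.
\begin{enumerate}
\item[(a$_q$)] $\nabla X_q=\nabla X_{q-1}+n_qb_q+e_q$, where $b_q$ has zero mean in the phase. At radius $1/\lambda_{q-1}$ we have $[\nabla X_{q-1}]+[b_q]\le d_q^{-C}$ and $[e_q]\le\lambda_q^{-1/10}$.
\item[(b$_q$)] The path of $X_q$ in the direction $\mu_{q+1}$ is a $d_q^{-C}$-path on $[0,T_{q+1}]$. Call its amplitude $\bv_{q+1}$. For $q\ge1$ it has a return of defect in $[d_{q+1}/2,2d_{q+1}]$.
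\end{enumerate}
For $q=0$ take $X_{-1}=X_0$, $b_0=e_0=0$ and $\mu_0=\mu_1=\sqrt3$, and use Lemmas~\ref{beam} and~\ref{psi}.

Let $q\ge1$. Apply Proposition~\ref{step} to the path in (b$_{q-1}$) with $d_+=d_{q+1}$. For $q=1$ we use case (I) with $d=d_1$, and otherwise case (II). This gives $A_q$ and $\nu_q$, and we put $\mu_{q+1}=\mu_q+\nu_q$. Since $\sum|\nu_q|$ is small, all $\mu_q$ lie in $[1,2]$. Next apply Proposition~\ref{add} on $[0,T_q]$ with
\[
(X_-,X)=(X_{q-2},X_{q-1}),\quad \bv=A_q\bv_q,\quad P=d_q^{-5},\quad (r,\lambda,\lambda_+)=(\lambda_{q-2}^{-1},\lambda_{q-1},\lambda_q).
\]
Hypothesis (i) is (a$_{q-1}$). It remains to choose $\Lambda$ and $Q$.
\begin{itemize}
\item For $q\le2$ we have $X_-=X_0$, and Lemma~\ref{growth} gives (ii) with $\Lambda=0.6\delta$. By Lemma~\ref{psi} and case (I), $G^2\le P^Ce^{-0.62\delta(T_q-t)}$. So $Q=P^C$ works.
\item For $q\ge3$, Lemma~\ref{inv}(a) gives (ii) with $\Lambda=d_{q-2}^{-C}$. We take $Q=P^2e^{\Lambda T_q}\le\exp(d_{q-2}^{-C})$.
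\end{itemize}
In both cases $\lambda_q\ge(Q\lambda_{q-1})^{C_1}$ if $B$ is large. We obtain $X_q$ and (a$_q$).

The path of $X_q$ in the direction $\mu_{q+1}$ differs from the successor by at most $C\lambda_q^{-1/10}\le Cd_{q+3}^{1/10}$ in $C^2$. So Lemma~\ref{prop} gives (b$_q$), with $0<T_q-T_{q+1}\le2d_q^{1/4}$. This completes the induction. The times $T_q$ decrease to some $T_\infty\ge T_0-21$.

After collapsing, $X_q$ has initial velocity $u_0^q=\nabla^\perp(\psi_0+\dots+\psi_q)$. For $q\ge1$, $\psi_q$ is supported in $[-1,1]^2$, and
\[
\|\nabla\psi_q\|_{H^l}\le C_l\,d_q^{-4}|w_q(0)|\lambda_q^l\qquad\text{for every }l .
\]
For $q\le2$ we have $|w_q(0)|\le d_1^{-C}e^{-0.31\delta T_q}\le d_1^{-C}\kappa^{0.3\eta K}$. The numbers $d_q$ and $\lambda_q$ with $q\le2$ are fixed powers of $\kappa$. So we can choose $K=K(m)$ such that these two terms are $O(\kappa)$ in $H^m$. For $q\ge3$ we have $|w_q(0)|\le\exp(-cd_{q-1}^{-1/10})$, while $\lambda_q=\exp(d_{q-1}^{-1/20})$. These terms are summable in every $H^l$, and their sum is $O(\kappa)$ in $H^m$. Thus $u_0^q$ converges in every $H^l$ to a divergence-free $u_0\in C_c^\infty$. By \eqref{size}, $u_0$ has the size stated in the theorem.

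Suppose that the solution with data $(u_0,0)$ had lifespan $T_*>T_\infty$. By continuous dependence, for large $q$ the solutions with data $(u_0^q,0)$ would be uniformly Lipschitz on $[0,T_q]$. Their flow maps would then have uniformly bounded gradients. By Lemma~\ref{ident} these gradients are $\nabla X_q$. But $|D_{\mu_q}X_{q-1}(t,0)|\ge d_{q-1}^C$ by (b$_{q-1}$), so
\[
|\p_1X_q(T_q,0)|\ge|A_q|\,d_{q-1}^{C}-d_{q-1}^{-C}-1\ge d_q^{-1/2}\to\infty .
\]
This contradiction shows that $T_*\le T_\infty\le1/\kappa$. \qed

\appendix
\section{Appendix: two model equations}
\begin{lemma}\label{A1}
Let $b>0$, $Z=x^2-b$ and $E=Z^2-\sqrt3Z+1$. Let $(a,W)$ solve
\begin{equation}\label{M1}
a_x=W/E,\qquad W_x=-2Za,
\end{equation}
with $a\sim x^{-2}$ and $W\sim2|x|$ as $x\to-\infty$. Let $\vartheta$ be the continuous argument of $W+ia$ with $\vartheta(-\infty)=0$. Then $\vartheta$ increases strictly on $(-\infty,-\sqrt b\,]$. There are $0<b_0<b_1$ such that $\vartheta(-\sqrt b)>\pi/2$ for $b=b_0$ and $\vartheta(-\sqrt b)<\pi/2$ for $b=b_1$.
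\end{lemma}
\begin{proof}
Monotonicity follows from $\vartheta_x=(W^2/E+2Za^2)/(W^2+a^2)$. Let $\mathfrak a(Z)=\int_Z^\infty dZ'/E(Z')$, so that $\mathfrak a=Z^{-1}+O(Z^{-2})$ for large $Z$.

\emph{Large $b$.} The ratio $q=a/W$ solves $q_x=1/E+2Zq^2$. The function $\bar q=3\mathfrak a/(4|x|)$ exceeds $q$ near $-\infty$. It is a strict supersolution where $x^2>E\mathfrak a(\frac94Z\mathfrak a-\frac32)$. The right side is $\frac34Z+O(1)$ on $Z\ge0$, and $x^2=Z+b$. So for large $b$ the ratio $q$ stays finite up to $x=-\sqrt b$.

\emph{Small $b$.} Suppose that $\vartheta(-\sqrt b)\le\pi/2$. Then $V=W/a\ge0$ on $(-\infty,-\sqrt b\,]$, and
\[
E\mathfrak a_x^2-2Z\mathfrak a^2=E(\mathfrak a_x-V\mathfrak a/E)^2+(V\mathfrak a^2)_x .
\]
Since $V\mathfrak a^2\to0$ at $-\infty$, the integral of the left side over $(-\infty,-\sqrt b\,]$ is nonnegative. As $b\to0$ this integral tends to
\[
\int_0^\infty\frac{2Z^{1/2}}{E}\,dZ-\int_0^\infty Z^{1/2}\mathfrak a^2\,dZ .
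\]
The first term equals $2\pi/\sqrt{2-\sqrt3}<12.2$. For the second, $\mathfrak a(Z)+\mathfrak a(1/Z)=\mathfrak a(0)=5\pi/3$. By the Cauchy--Schwarz inequality,
\[
\int_0^\infty Z^{1/2}\mathfrak a^2=\int_0^1\big(Z^{1/2}\mathfrak a(Z)^2+Z^{-5/2}\mathfrak a(1/Z)^2\big)\ge\frac{25\pi^2}9\int_0^1\frac{Z^{1/2}\,dZ}{1+Z^3}=\frac{25\pi^3}{54}>14.3 .
\]
The limit is negative, which is a contradiction for small $b$.
\end{proof}

\begin{lemma}\label{A2}
Let $S=z^2(3-z)/6$, $H=(1-z)S$, $z_c\in[\frac23,1)$ and $\gamma=H(z_c)$. Let $R>0$ solve
\begin{equation}\label{M2}
R_z=\gamma/S^2-R^2\qquad\text{on }(0,1],
\end{equation}
and put $V=R-S_z/S$. Then $V(z_c)>0$ if $z_c=\frac23$. There is $z_1\in(\frac23,1)$ such that $V(z_c)<0$ if $z_c=z_1$. If $V(z_c)=0$, then $V>0$ on $(0,z_c)$.
\end{lemma}
\begin{proof}
The function $Y=\exp\int R$ solves $Y_{zz}=\gamma Y/S^2$. It is positive, increasing and convex, so $Y$ and $Y_z$ are bounded near $0$. The function $Y_b=ze^{-b/z}$ solves $(Y_b)_{zz}=b^2z^{-4}Y_b$. The Wronskian of $Y$ and $Y_b$ vanishes at $0$, and its derivative is $(\gamma S^{-2}-b^2z^{-4})YY_b$. Since $z^2/3\le S\le z^2/2$, the choices $b=2\sqrt\gamma$ and $b=3\sqrt\gamma$ give
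\[
\frac{2\sqrt\gamma}{z^2}\le V+\frac1z-\frac1{3-z}\le\frac{3\sqrt\gamma}{z^2}.
\]
For $z_c=\frac23$ we have $\gamma=\frac{14}{243}$, and so $V(z_c)\ge\sqrt{7/6}-\frac{15}{14}>0$. As $z_c\to1$ we have $\gamma\to0$ and $V(z_c)\to-\frac12$.

Finally, $SYV=SY_z-S_zY$ vanishes at $0$ and has derivative $(\gamma-H)Y/S$. On $(0,z_c)$ this derivative is first positive and then negative, because $H$ has its only maximum at $(3-\sqrt3)/2<\frac23$. If $SYV$ also vanishes at $z_c$, it is therefore positive in between.
\end{proof}

\end{document}
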